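\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\oc}{\mathcal{O}}
\newcommand{\ic}{\mathcal{I}}
\newcommand{\hc}{\mathcal{H}}
\newcommand{\xc}{\mathcal{X}}
\newcommand{\yc}{\mathcal{Y}}
\newcommand{\gc}{\mathcal{G}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bK}{\overline{K}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title[N\'eron-Severi group of a Zariski general hypersurface]
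{N\'eron-Severi group of a Zariski general hypersurface over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth projective variety of odd dimension at least five over a number field $K$, whose reduction at some place has no point of degree at most four. We prove that, in large degree, the Noether-Lefschetz Theorem with base locus holds for every $K$-rational hypersurface of $Y$ outside a proper Zariski closed subset. No condition is imposed on the height or on the reduction of the hypersurface. For arbitrary $Y$ we obtain the same conclusion for hypersurfaces whose reduction at one fixed place is smooth at its points of degree at most four.
\end{abstract}

\maketitle

\section{Introduction}

The Noether-Lefschetz Theorem, and its extension by Lopez \cite{Lopez} to surfaces through a given curve, compute the algebraic classes on a \emph{very general} member of a linear system. The analogue in higher dimension is due to Otwinowska and Saito \cite{OS} with rational coefficients, and to Di Gennaro and Franco \cite{DF2}, \cite{DF3} with integral coefficients.

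Throughout the paper $Y\subset\Proj$ is a smooth, geometrically connected, projective variety of dimension $m+1=2r+1$ over a subfield of $\C$. We fix a closed subscheme $Z\subset Y$, possibly empty, such that the general member of $|H^0(Y,\ic_Z(d))|$ is smooth for $d\gg0$. For a smooth member $X$, let $NS_r(X;\Z)\subset H^m(X;\Z)$ be the group of classes of $r$-dimensional cycles \emph{defined over $\C$}. Let $H^m(X;\Z)_Z$ be the subgroup spanned by the $r$-dimensional components of $Z_\C$.

\begin{theorem}[\cite{DF2}, Theorem 1.1]\label{known}
If $d\gg0$, a very general complex hypersurface $X\in|H^0(Y,\ic_Z(d))|$ satisfies
\begin{equation}\label{NL}
NS_r(X;\Z)=\left[NS_r(X;\Z)\cap H^m(Y;\Z)\right]\oplus H^m(X;\Z)_Z .
\end{equation}
\end{theorem}

Call a smooth member \emph{exceptional} if (\ref{NL}) fails. Theorem \ref{known} confines the exceptional members to countably many proper subvarieties, so it gives no information on hypersurfaces over a number field. For surfaces in $\Proj^3$ the exceptional members are in fact dense \cite{CHM}. For $m\geq4$ the Zilber-Pink conjecture predicts that they are not Zariski dense, so that ``very general'' should mean ``general''. Baldi, Klingler and Ullmo \cite{BKU} proved this for the Hodge loci of positive period dimension. Their method leaves the isolated points untouched.

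Over a number field, non-exceptional members are known to be abundant (\cite{Terasoma}, \cite{Andre}, \cite{MP}, \cite{BBU}). In a one-parameter family with large monodromy, only finitely many rational members are exceptional, by Cadoret and Tamagawa \cite{CT}. Over a base of higher dimension, Lawrence and Venkatesh \cite{LV} obtain non-density for \emph{integral} points, that is, under the assumption of good reduction outside a fixed finite set of primes. Related work on integral points of Tate loci has been announced by Cadoret and Stix. Our purpose is to treat all the rational points of the whole linear system.

\begin{theorem}\label{global}
Let $Y$ and $Z$ be defined over a number field $K$, with $m\geq4$. Suppose that, at some finite place $v$, there is a projective model of $Y$ over $\oc_{K_v}$ whose special fibre has no closed point of degree $\leq4$. Then for every $d\gg0$ there is a dense Zariski open subset $U\subset|H^0(Y,\ic_Z(d))|$ such that \emph{every} $X\in U(K)$ satisfies (\ref{NL}).
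\end{theorem}

\begin{example}\label{septic}
Let $Y\subset\Proj^6_\Q$ be any smooth septic whose equation reduces, modulo some prime $p$, to the norm form of $\F_{p^7}/\F_p$. This form has no nontrivial zero over $\F_{p^j}$ for $j\leq4$, because $\F_{p^7}\otimes\F_{p^j}$ is a field. Hence for $d\gg0$ there is a nonzero polynomial $P$ with the following property. If $F$ is a rational form of degree $d$ and $P(F)\neq0$, then every complex surface in the fourfold $Y\cap\{F=0\}$ is homologous to an integral multiple of a linear section.

More generally, start from any smooth projective variety of dimension $m+2$ over $K$, and any place $v$. In each large degree there is a form over the residue field which vanishes at none of the finitely many points of degree $\leq4$ of the reduction. Every smooth section $Y$ cut out by a lift of this form satisfies the hypothesis.
\end{example}

Theorem \ref{global} is a special case of a local statement, which applies to every $Y$, including $\Proj^{m+1}$. A finite extension of $\Q_p$ is regarded as a subfield of $\C$ by means of a fixed field isomorphism $\C_p\cong\C$.

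\begin{theorem}\label{local}
Let $Y$ and $Z$ be defined over a finite extension $K$ of $\Q_p$, with $m\geq4$, and let $\yc$ be a projective model of $Y$ over $\oc_K$. Say that a smooth hypersurface $X\subset Y$ over $K$ is \emph{mild} if its closure in $\yc$ is smooth over $\oc_K$ at all the closed points of degree $\leq4$ of its special fibre. Then, for every $d\gg0$, the mild exceptional hypersurfaces are not Zariski dense in $|H^0(Y,\ic_Z(d))|$.
\end{theorem}

The general strategy is that of \cite{LV}. An exceptional class forces the Hodge filtration to meet a generalized eigenspace of a $p$-adic Frobenius operator. If the eigenspaces are small, the Ax-Schanuel Theorem of Bakker and Tsimerman \cite{BT} turns this into an algebraic condition on $X$.

For rational points two new difficulties arise. First, they accumulate $p$-adically on the discriminant, so Frobenius must be controlled up to the boundary. This is done in Proposition \ref{boundary}. Second, the bound on Frobenius in \cite{LV} rests on Faltings' finiteness of Galois representations with prescribed ramification, which is no longer available. We are thus led to a purely local problem.

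\begin{question}
{\it How large can the multiplicity of a Frobenius eigenvalue be, on the middle cohomology of a variety with arbitrarily bad reduction?}
\end{question}

Our answer is the technical core of the paper. We write $\chi$ for the Euler characteristic and $\beta$ for the sum of the Betti numbers. Multiplicities are always those of roots of the characteristic polynomial.

\begin{theorem}\label{maintech}
Let $K$ be a finite extension of $\Q_p$ with residue field $\F_q$, let $\sigma\in\mathrm{Gal}(\bK/K)$ lift the geometric Frobenius, and let $\ell\neq p$. Let $\xc\subset\Proj^M_{\oc_K}$ be a flat closed subscheme whose generic fibre $X$ is smooth of even dimension $m$. Assume that $\xc$ is smooth over $\oc_K$ at the closed points of degree $\leq4$ of its special fibre. Then each eigenvalue of $\sigma$ on $H^m(X_{\bK},\Ql)$ has multiplicity at most
$$
\frac{\chi(X)}5+\sum_{j=1}^4\#\xc(\F_{q^j})+(q^{2m}+1)\sum_{s=1}^m4^s\beta(X_s),
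$$
where $X_s$ is a general linear section of $X_{\bK}$ of codimension $s$.
\end{theorem}

The proof applies the positivity argument of Drinfeld and Vl\u{a}du\c{t} \cite{VD} to each simple constituent of the sheaf of nearby cycles. Away from the points of small degree, the special fibre may be non-reduced and the ramification may be wild.

\begin{remark}
These results fall short of the full Zilber-Pink prediction. They concern algebraic classes rather than Hodge classes. The bound on $d$ and the open set $U$ depend on $K$. For $Y=\Proj^{m+1}$ we do not know how to remove the word ``mild'' from Theorem \ref{local}.
\end{remark}

\section{Some preliminary facts}

\begin{notations}\label{complex}
Until Lemma \ref{AS} we work over $\C$, with $m\geq4$ and $d\gg0$. Let $S\subset L:=H^0(Y,\ic_Z(d))$ be the open set of equations of smooth hypersurfaces, and put $n:=\dim S$. For $X$ in this family set
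$$
I:=H^m(Y;\Q)+H^m(X;\Q)_Z,\qquad V:=H^m(X;\Q)/I\cong I^{\perp}.
$$
The spaces $V$ form a polarized variation of Hodge structure on $S$. We denote by $\Gamma\subset O(V)$ its monodromy group, and we put
$$
c:=\dim V_\C/F^rV_\C,\qquad \nu:=d^{m+1}\deg Y .
$$
The representation of $\Gamma$ on $V$ is irreducible (\cite{DF1}, Theorem 1.2). Implied constants are independent of $d$ and $X$.
\end{notations}

\begin{lemma}\label{numbers}
We have $b_i(X)=O(1)$ for $i\neq m$, and
$$
\chi(X)=\nu+O(d^m),\qquad n\leq\frac{\nu}{120}+O(d^m),\qquad c\geq\frac{27}{120}\,\nu+O(d^m).
$$
\end{lemma}
\begin{proof}
The first three assertions follow from the Lefschetz Hyperplane Theorem, from adjunction, and from $h^0(\oc_Y(d))=\nu/(m+1)!+O(d^m)$. The conormal sequence gives
$$
\chi(\Omega^r_X)=\sum_{j=0}^r(-1)^j\left[\chi(\Omega_Y^{r-j}(-jd))-\chi(\Omega_Y^{r-j}(-jd-d))\right].
$$
By Riemann-Roch, $h^{r,r}(X)=a_m\nu+O(d^m)$, where $a_m$ depends only on $m$. We may therefore compute $a_m$ for $Y=\Proj^{m+1}$. There, by Griffiths' description, the primitive Hodge number counts the integral points of $[1,d-1]^{m+2}$ with sum $(r+1)d$. So $a_m$ is the probability that a sum of $m+1$ independent uniform variables in $[0,1]$ lies in $[r,r+1]$.

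For five variables this probability is $66/120$. No other interval of length one has larger probability, since the density is symmetric and unimodal. Conditioning on the remaining variables gives $a_m\leq66/120$ for all $m\geq4$. Finally $2c=b_m(X)-h^{r,r}(X)+O(1)$.
\end{proof}

The passage from rational to integral coefficients is supplied by \cite{DF3}.

\begin{lemma}\label{integral}
A smooth member $X$ satisfies (\ref{NL}) as soon as $NS_r(X;\Q)\subset I$.
\end{lemma}
\begin{proof}
We claim that the sum $A:=H^m(Y;\Z)+H^m(X;\Z)_Z$ is direct, and that $H^m(X;\Z)/A$ is torsion free. As $S$ is connected, it is enough to check this on one member.

Intersect a general member with $r$ general hypersurfaces through $Z$, of large degrees $d_r<\dots<d_1<d$. We obtain a complete intersection $\Delta\supset Z$ of dimension $r$. By Bertini it has a component $R\not\subset Z$ of multiplicity one. Let $X$ be very general through $\Delta$. By (\cite{DF3}, Theorem 4.6 and its proof), the quotient of $H^m(X;\Z)$ by $A':=H^m(Y;\Z)+H^m(X;\Z)_\Delta$ is torsion free, and the components of $\Delta$ other than $R$ are independent modulo $H^m(Y;\Z)$. Since $[\Delta]\in H^m(Y;\Z)$, these components form a basis of $A'/H^m(Y;\Z)$. The $r$-dimensional components of $Z$ are among them, and the claim follows.

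Now the hypothesis gives $NS_r(X;\Z)\subset A$. This implies (\ref{NL}), because $H^m(X;\Z)_Z$ consists of algebraic classes.
\end{proof}

\begin{lemma}\label{monodromy}
The Zariski closure of $\Gamma$ is $O(V)$.
\end{lemma}
\begin{proof}
Put $L_2:=H^0(Y,\ic_Z^2(d))$. The projection $S\to L/L_2$ is a topological fibration over a dense Zariski open set. Hence the monodromy group $\Gamma_1$ of a general fibre is normal in $\Gamma$.

Such a fibre is $(F+L_2)\cap S$, with $F\in S$. All the members of the affine space $F+L_2$ are smooth along $Z$. For $d\gg0$, the space $L_2$ generates the $2$-jets at any point of $Y-Z$, and the $1$-jets at any two such points. So the singular members of $F+L_2$ form an irreducible hypersurface, whose general point has exactly one node. By the Picard-Lefschetz formula, $\Gamma_1$ is generated by the reflections in a single $\Gamma_1$-orbit of vanishing cycles.

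The span of this orbit is a nonzero subspace of $I^\perp$. It is $\Gamma$-stable because $\Gamma_1$ is normal, so it is all of $I^\perp\cong V$. In this situation $\Gamma_1$ is either finite or Zariski dense in $O(V)$ (\cite{Weil2}, Lemme 4.4.2). If it were finite, the reflections would be morphisms of Hodge structures. Then $V$ would be of type $(r,r)$, whereas $c>0$.
\end{proof}

\begin{lemma}\label{AS}
Let $S'\to S$ be a dominant morphism, with $S'$ smooth, irreducible and affine of dimension $n$. Let $a\in S'$, and let $\cc\subset V_{a,\C}$ be a closed algebraic cone with $\dim\cc\leq c-n$. In the Grassmannian of subspaces of codimension $c$ of $V_{a,\C}$, let $\Omega$ be the closed subvariety of those meeting $\cc-\{0\}$. Let $\Phi$ be the germ at $a$ of the map sending a point to the parallel transport of its $F^r$. Then the ideal of $\Phi^{-1}(\Omega)$ in $\widehat{\oc}_{S',a}$ contains a nonzero regular function on $S'$.
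\end{lemma}
\begin{proof}
The monodromy group of $S'$ has finite index in $\Gamma$. By Lemma \ref{monodromy}, its connected algebraic monodromy group is $SO(V)$. Let $\check D$ be the orbit of the Hodge flag under $SO(V_\C)$.

This group has two orbits on the lines of $V_\C$: the quadric of isotropic lines and its complement. The subspace $\Proj(F^r)$ meets each of them in codimension $c$, since $F^r$ is not totally isotropic. By homogeneity, the flags whose $F^r$ contains a given line have codimension $c$ in $\check D$. Thus the inverse image $\check\Omega\subset\check D$ of $\Omega$ has codimension at least $c-(\dim\cc-1)>n$.

The Ax-Schanuel Theorem (\cite{BT}, Theorem 1.1) concerns the intersection of an algebraic subvariety of $S'\times\check D$ with the graph of the period map. It says that a component of dimension larger than expected projects into a proper algebraic subvariety of $S'$. For $S'\times\check\Omega$ the expected dimension is negative, so this applies to every component (compare with \cite{LV}, \S9). The germ $\Phi^{-1}(\Omega)$ has finitely many components. Hence a nonzero regular function vanishes on it, and by the analytic Nullstellensatz a power of this function lies in its ideal.
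\end{proof}

\begin{notations}\label{HK}
From now on $K$ is a finite extension of $\Q_p$ with residue field $\F_q$, $q=p^f$, and $\sigma$ is a lift of the geometric Frobenius.

\medskip
(i) {\it Hyodo-Kato cohomology.} Let $T$ be a smooth quasi-compact dagger (that is, overconvergent rigid) variety over $K$. Its geometric Hyodo-Kato cohomology is a finite dimensional $\Q_p^{\mathrm{nr}}$-vector space, with commuting semilinear actions of a Frobenius $\varphi$ and of $\mathrm{Gal}(\bK/K)$. There is a natural isomorphism
$$
H^i_{\mathrm{HK}}(T_{\C_p})\otimes_{\Q_p^{\mathrm{nr}}}\C_p\cong H^i_{\dR}(T)\otimes_K\C_p
$$
(\cite{CN1}, building on \cite{GK} and \cite{Beilinson}; see also \cite{BGV}). The operator $\sigma\varphi^f$ is linear. We denote by $g$ the resulting automorphism of $H^i_{\dR}(T)\otimes\C_p$. We need the following two properties.

\smallskip\noindent
a) The operator $g$ commutes with pull-back by any $K$-morphism.

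\smallskip\noindent
b) If $T$ is a smooth projective variety, then $g$ respects cup products. Moreover its characteristic polynomial is that of $\sigma$ on the Weil-Deligne representation attached to $D_{\mathrm{pst}}(H^i(T_{\bK},\Q_p))$. This is the semistable comparison theorem (\cite{Beilinson}, \cite{CN2}).

\medskip
(ii) {\it Comparison with $\ell$-adic cohomology.} Let $X$ be smooth and projective over $K$. By (\cite{Ochiai}, Theorems B and D), for every $j\geq1$ the alternating sum of the traces of $g^j$ is an integer, equal to the alternating sum of the traces of $\sigma^j$ on $H^*(X_{\bK},\Ql)$. Consequently the largest multiplicities of an eigenvalue on $H^m$, in the two theories, differ by at most $2\sum_{i\neq m}b_i(X)$.
\end{notations}

\begin{lemma}\label{stable}
Let $X$ be smooth, projective and geometrically connected of dimension $m=2r$ over $K$. The span of the classes of geometric $r$-cycles in $H^m_{\dR}(X)\otimes\C_p$ is contained in $F^r$ and is stable under $g$.
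\end{lemma}
\begin{proof}
Only the stability needs a proof. The span is generated by finitely many subvarieties defined over $\bK$. Take the union of their conjugates, and let $T$ be a resolution of it over $K$. The span is then the orthogonal complement of the kernel of the pull-back $H^m_{\dR}(X)\otimes\C_p\to H^m_{\dR}(T)\otimes\C_p$. This kernel is $g$-stable by a). By b), $g$ preserves the intersection form up to a scalar.
\end{proof}

\section{Proof of Theorem \ref{maintech}}

\begin{notations}
For a perverse $\Ql$-sheaf $P$ on $\Proj^M_{\overline\F_q}$, set
$$
h^i(P):=\dim H^i(\Proj^M_{\overline\F_q},P),\qquad \beta(P):=\sum_ih^i(P),\qquad e(P):=\sum_{i\neq0}h^i(P).
$$
Let $\Lambda_1\supset\Lambda_2\supset\dots$ be a general flag of linear subspaces, with $\Lambda_s$ of codimension $s$, and put $P_s:=P|_{\Lambda_s}[-s]$.

We denote by $\Psi:=R\Psi(\Ql)[m]$ the nearby cycles of $\xc$, viewed on $\Proj^M_{\overline\F_q}$. This is a perverse sheaf (\cite{Illusie}, \S4). The element $\sigma$ makes it a Weil sheaf over $\F_q$, and $H^i(\Psi)=H^{m+i}(X_{\bK},\Ql)$, with Frobenius acting as $\sigma$.
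\end{notations}

When $\Psi$ is replaced by its simple constituents, the Betti numbers may increase. The next two lemmas bound this increase. The first uses a familiar induction on hyperplane sections (compare with \cite{QST}). What matters for us is that its right hand side is additive in $P$.

\begin{lemma}\label{offmiddle}
If the support of $P$ has dimension $\leq m$, then
$$e(P)\leq2\sum_{s=1}^m4^{s-1}\chi(P_s).$$
\end{lemma}
\begin{proof}
The universal hyperplane is smooth over $\Proj^M$. By generic base change \cite{Finitude} over the dual projective space, the Verdier dual $\mathbb D(P_1)$ is therefore isomorphic to $(\mathbb DP)_1$ for general $\Lambda_1$. Both $P_1$ and $(\mathbb DP)_1$ satisfy the support condition, so $P_1$ is perverse.

The complement of $\Lambda_1$ is affine. By Artin's vanishing theorem (\cite{BBD}, \S4.1), the restriction $H^i(P)\to H^{i+1}(P_1)$ is injective for $i<0$. The same holds for $\mathbb DP$, and so $e(P)\leq2\beta(P_1)$. Hence
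$$
\beta(P)\leq\chi(P)+2e(P)\leq\chi(P)+4\beta(P_1).
$$
Now apply the last inequality to $P_1,\dots,P_m$, and use $P_{m+1}=0$.
\end{proof}

Because of wild ramification, $\Psi_s$ need not be the sheaf of nearby cycles of a linear section of $\xc$. An inequality is enough for our purposes.

\begin{lemma}\label{wild}
For $1\leq s\leq m$ we have $\beta(\Psi_s)\leq\beta(X_s)$.
\end{lemma}
\begin{proof}
Let $\gc$ be the Grassmannian over $\oc_K$ of linear subspaces of codimension $s$. The incidence scheme in $\xc\times\gc$ has a smooth projection $\pi_1$ to $\xc$, and a proper projection $\pi_2$ to $\gc$. Nearby cycles commute with smooth pull-back and with proper push-forward, so
$$
R\pi_{2*}\pi_1^*R\Psi(\Ql)\cong R\Psi_{\gc}(R\pi_{2*}\Ql).
$$
Take the stalk at a geometric generic point $\eta$ of the special fibre of $\gc$. By constructibility, the cohomology of the left hand side has total dimension $\beta(\Psi_s)$.

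On the right we obtain $R\Gamma(\mathrm{Spec}\,E,R\pi_{2*}\Ql)$, where $E$ is the fraction field of the strict henselization of $\gc_{\oc_{\bK}}$ at $\eta$. This ring is a henselian valuation ring, with value group $\Q$ and separably closed residue field. Hence the absolute Galois group of $E$ is a pro-$p$ group, and it has no higher cohomology with $\ell$-power torsion coefficients. The cohomology of the stalk is thus the space of Galois invariants in the cohomology of the geometric generic linear section of $X$. Its dimension is at most $\beta(X_s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintech}]
Let $P$ run through the Jordan-H\"older constituents of the perverse Weil sheaf $\Psi$, counted with multiplicity. We choose the flag general for all of them. Euler characteristics are additive, so Lemmas \ref{offmiddle} and \ref{wild} give
\begin{equation}\label{sums}
\sum_P\chi(P)=\chi(X),\qquad \sum_Pe(P)\leq\sum_{s=1}^m4^s\beta(X_s).
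\end{equation}
Let $\mu(P)$ be the largest multiplicity of a Frobenius eigenvalue on $H^0(P)$. By the long exact sequences of cohomology, it suffices to bound $\sum_P\mu(P)$.

Fix an isomorphism $\Ql\cong\C$. Each $P$ is the intermediate extension of an irreducible lisse Weil sheaf. Hence it becomes pure of weight $0$ after multiplying its Frobenius by a scalar (\cite{Lafforgue}, \S VII; \cite{Deligne}, \S1; \cite{BBD}, \S5.3; see also \cite{HZ} for the mixedness of $\Psi$). This normalization does not change $\mu(P)$. The eigenvalues on $H^i(P)$ now have absolute value $q^{i/2}$, and $H^i(P)=0$ for $|i|>m$.

On the smooth locus of $\xc$ we have $\Psi=\Ql[m]$. So, at a point of $\xc(\F_{q^j})$ with $j\leq4$, exactly one constituent has a nonzero stalk. This stalk has dimension one, and its normalized trace has absolute value $\leq1$. Let $t(P)$ be the number of pairs $(j,y)$, with $j\leq4$ and $y\in\xc(\F_{q^j})$, such that $P_y\neq0$. Then
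\begin{equation}\label{points}
\sum_Pt(P)=\sum_{j=1}^4\#\xc(\F_{q^j}).
\end{equation}

Let $z_1,\dots,z_h$ be the eigenvalues on $H^0(P)$. They lie on the unit circle, and the trace formula yields
$$
\Big|\sum_kz_k^j\Big|\leq t(P)+q^{2m}e(P),\qquad 1\leq j\leq4 .
$$
Let $\alpha$ be an eigenvalue of multiplicity $\mu(P)$, and put $w_k:=z_k/\alpha$. Then
$$
25\,\mu(P)\leq\sum_k|1+w_k+\dots+w_k^4|^2=5h+2\sum_{j=1}^4(5-j)\,\mathrm{Re}\sum_kw_k^j .
$$
Since $h\leq\chi(P)+e(P)$, we find
$$
\mu(P)\leq\frac{\chi(P)}5+t(P)+(q^{2m}+1)\,e(P).
$$
This also holds when $h=0$. We conclude by summing over $P$, and using (\ref{sums}) and (\ref{points}).
\end{proof}

\section{Proof of Theorems \ref{global} and \ref{local}}

Near a smooth fibre, Frobenius is constant with respect to the Gauss-Manin connection (compare with \cite{Shimizu}). We need a version of this fact near the boundary. To obtain it we adapt Beilinson's construction of unipotent nearby cycles \cite{Glue}, realizing the logarithm by means of elliptic curves.

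\begin{notations}\label{chart}
Let $B$ be a smooth connected affine $K$-variety with \'etale coordinates $u_1,\dots,u_n$, all vanishing at a point $o\in B(K)$. Put $B^\times:=\{u_1\cdots u_n\neq0\}$. Consider a smooth projective family over $B^\times$, with fibres $X_x$, whose $m$-th cohomology has unipotent local monodromy along the divisors $u_i=0$.

Let $(\hc,\nabla)$ be Deligne's canonical extension to $B$ of the relative $H^m_{\dR}$. It has logarithmic poles and nilpotent residues. Let $b$ be its rank. For $x\in B^\times(K)$ we write $g_x$ for the operator $g$ on $\hc_x\otimes\C_p$. If $D$ is a $p$-adic closed polydisc centred at $o$, we put $D^\times:=D\cap B^\times$.
\end{notations}

\begin{lemma}\label{frame}
On a sufficiently small polydisc $D$ there is an analytic trivialization $\hc|_D=W\otimes_K\oc_D$ in which
$$\nabla=d+\sum_iN_i\,\frac{du_i}{u_i},$$
where the $N_i$ are commuting nilpotent endomorphisms of $W$. The horizontal sections on any polyannulus in $D^\times$ are the constant vectors killed by all the $N_i$.
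\end{lemma}
\begin{proof}
Put $\theta:=\sum u_i\partial_i$. In a basis near $o$, write $\nabla_\theta=\theta+\sum_{j\geq0}A_j$, with $A_j$ homogeneous of degree $j$. The matrix $A_0$ is nilpotent. The change of basis $G=1+\sum_{k\geq1}G_k$ defined by
$$
(k+\mathrm{ad}\,A_0)\,G_k=-\sum_{j=1}^kA_jG_{k-j}
$$
transforms $\nabla_\theta$ into $\theta+A_0$. For a suitable $R\geq1$ we have $\|A_j\|\leq R^j$ for $j\geq1$, and $\|(k+\mathrm{ad}\,A_0)^{-1}\|\leq R|k|^{-2b}$. By induction $\|G_k\|\leq R^{2k}|k!|^{-2b}$, so $G$ converges and is invertible near $o$.

In the new basis write $\nabla_{u_i\partial_i}=u_i\partial_i+N_i(u)$. Integrability gives $(\theta+\mathrm{ad}\,A_0)N_i=0$. Hence $N_i$ is constant, equal to the residue at $o$. Finally, the coefficient of $u_1^{k_1}\cdots u_n^{k_n}$ in a horizontal Laurent series is killed by $k_i+N_i$, which is invertible unless $k_i=0$.
\end{proof}

For $z\in\C_p^n$ we write $z\cdot N:=\sum z_iN_i$.

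\begin{proposition}\label{boundary}
If $D$ is small enough, there is an automorphism $g_o$ of $W\otimes\C_p$ with the following property. For every $x\in D^\times(K)$ there are $z\in\C_p^n$ and $\kappa\in\C_p^*$ such that
$$
g_x=\kappa\,\exp(-z\cdot N)\,g_o\,\exp(z\cdot N).
$$
\end{proposition}
\begin{proof}
Let $E_i$ be the Legendre family $y^2=t(t-1)(t-u_i)$. Its monodromy at $u_i=0$ is unipotent and nontrivial. By Lemma \ref{frame}, after shrinking $D$, its relative $H^1_{\dR}$ has a basis $e_i,e_i'$ with
$$\nabla e_i=0,\qquad \nabla e_i'=e_i\,\frac{du_i}{u_i}.$$
We may also assume that its $j$-invariant is non-integral throughout $D^\times$.

Form the fibre product of the given family with $b$ copies of each $E_i$, and call its fibres $X'_x$. Its relative de Rham cohomology in degree $k:=m+nb$ contains the flat subbundle
$$
\hc':=\hc\otimes\bigotimes_{i=1}^n\mathrm{Sym}^bH^1_{\dR}(E_i).
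$$
By Notations \ref{HK}, (i), for $x\in D^\times(K)$ the operator $g$ preserves $\hc'_x\otimes\C_p$, and acts on it factor by factor.

Identify $e_i^{b-j}e_i'^{\,j}$ with $\tau_i^j$, where $\tau_i$ is a variable. The constant sections of $\hc'$ become the $W$-valued polynomials of degree $\leq b$ in each $\tau_i$, and the residues become $N_i+\partial/\partial\tau_i$. So, on any polyannulus, the space of horizontal sections of $\hc'\otimes\C_p$ is
$$
\mathbf H=\{\exp(-\tau\cdot N)\,w\ :\ w\in W\otimes\C_p\}\cong W\otimes\C_p .
$$

We claim that there is an automorphism $g_o$ of $\mathbf H$ such that, for all $x\in D^\times(K)$, the injection $\mathbf H\to\hc'_x\otimes\C_p$ carries $g_o$ to $g$.

Let $A\subset D^\times$ be a closed polyannulus containing a $K$-point. We give it its dagger structure, having shrunk $D$ so that our bases are overconvergent. Let $T$ be the total space of the fibre product over $A$. It is a smooth quasi-compact dagger variety. The Leray spectral sequence of $T\to A$ in de Rham cohomology degenerates, by the Hard Lefschetz Theorem on the fibres and Deligne's criterion \cite{Degeneration}. Hence $H^k_{\dR}(T)$ surjects onto the space of horizontal sections of the relative $H^k_{\dR}$ over $A$.

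A horizontal section is determined by its value at any point. So the kernel of this surjection is the kernel of the restriction to $X'_x$, for any $x\in A(K)$. It is $g$-stable by functoriality. Therefore $g$ acts on the horizontal sections, compatibly with evaluation at all the points of $A(K)$. The subspace $\mathbf H$ consists of the sections whose value at $x$ lies in $\hc'_x\otimes\C_p$, so it is stable. The action on $\mathbf H$ is determined by a single $x$, so it does not change when $A$ is enlarged. The polyannuli exhaust $D^\times$, and the claim is proved.

Now fix $x\in D^\times(K)$. The curve $E_{i,x}$ is a Tate curve up to a quadratic twist. Hence the two eigenvalues of $g$ on its $H^1$ have ratio $q$, and in particular they are distinct. So the dual space has a basis of eigenvectors. One of them, say $\xi_i$, does not vanish on $e_i$. Normalize it by $\xi_i(e_i)=1$, and put $z_i:=\xi_i(e_i')$.

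Contraction with $\bigotimes_i\xi_i^{\otimes b}$ is a map $\hc'_x\otimes\C_p\to\hc_x\otimes\C_p$ which commutes with $g$ up to a nonzero scalar. In terms of polynomials it is the substitution $\tau=z$. Its restriction to $\mathbf H\cong W\otimes\C_p$ is therefore $\exp(-z\cdot N)$, and this is the required formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We use Notations \ref{complex}. The variety $S$ and the de Rham bundles corresponding to $I$ and $V$ are now defined over $K$. Let $\Sigma\subset S(K)$ be the set of equations of mild exceptional hypersurfaces. It is stable under $K^*$, so it suffices to show that it is not Zariski dense in $S$.

\medskip
$\bullet$ {\it The numerical inequality.}

Fix an embedding $\yc\subset\Proj^M_{\oc_K}$, and apply Theorem \ref{maintech} to the closure of a mild $X$. The numbers $\#\xc(\F_{q^j})$ are bounded by those of $\yc$. For $s\geq1$, the section $X_s$ is a smooth divisor of class $\oc(d)$ in a general linear section of $Y$, which has dimension $\leq m$. Hence $\beta(X_s)=O(d^m)$, by adjunction and the Lefschetz Hyperplane Theorem.

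By Notations \ref{HK}, (ii), and Lemma \ref{numbers}, the generalized eigenspaces of $g$ on $H^m_{\dR}(X)\otimes\C_p$ have dimension at most $\mu$, where $\mu=\nu/5+O(d^m)$ does not depend on $X$. Since $\frac15+\frac2{120}<\frac{27}{120}$, Lemma \ref{numbers} gives
\begin{equation}\label{key}
\mu+2n\leq c\qquad\text{for } d\gg0 .
\end{equation}
We fix such a $d$.

\medskip
$\bullet$ {\it Reduction to a punctured polydisc.}

Choose a smooth projective compactification $\overline S$ of $S$ over $K$, whose boundary has strict normal crossings. Let $y\in\overline S(K)$. On an affine neighbourhood of $y$ choose \'etale coordinates $t_1,\dots,t_n$, vanishing at $y$, such that the boundary lies in $\{t_1\cdots t_n=0\}$. By the Monodromy Theorem there is an integer $e\geq1$ such that the $e$-th powers of the local monodromies are unipotent.

Let $\gamma_1,\dots,\gamma_n$ run through representatives of the finite group $K^*/K^{*e}$. The substitutions $t_i=\gamma_iu_i^e$ define finitely many pointed varieties $(B,o)$ as in Notations \ref{chart}, with \'etale maps $B^\times\to S$. In each of them take a polydisc $D$ as in Proposition \ref{boundary}, as small as we please. Every $K$-point sufficiently close to $y$, with $t_1\cdots t_n\neq0$, lifts to one of the sets $D^\times(K)$.

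The space $\overline S(K)$ is compact. So, outside a proper Zariski closed subset, $S(K)$ is covered by the images of finitely many sets $D^\times(K)$. It remains to prove that the inverse image $\Sigma_D\subset D^\times(K)$ of $\Sigma$ is not Zariski dense in $B$. We may assume that $\Sigma_D$ is not empty. Then Proposition \ref{boundary} shows that the generalized eigenspaces $W_\alpha$ of $g_o$ have dimension $\leq\mu$.

\medskip
$\bullet$ {\it Analytic equations for $\Sigma_D$.}

Extend scalars to $\C_p$. The subbundle $I$ is spanned by horizontal sections. By Lemma \ref{frame} it corresponds to a constant subspace of $W\otimes\C_p$, killed by the $N_i$. Let $\overline W$ be the quotient. It trivializes the bundle $V$ on $D^\times$.

Let $\cc_\alpha\subset\overline W$ be the Zariski closure of the image of
$$\bigcup_{z\in\C_p^n}\exp(z\cdot N)\,W_\alpha .$$
This is a cone, invariant under all the $\exp(z\cdot N)$. By (\ref{key}) we have
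$$\dim\cc_\alpha\leq\mu+n\leq c-n.$$
Let $\Omega_\alpha$ be the variety of subspaces of codimension $c$ of $\overline W$ which meet $\cc_\alpha-\{0\}$. For $x\in D^\times$, let $F_x\subset\overline W$ be the subspace $F^rV_x$.

Let $x\in\Sigma_D$. By Lemma \ref{integral}, the span of the algebraic classes of $X_x$ is not contained in $I$. By Lemma \ref{stable}, it contains a generalized eigenvector of $g_x$ which lies in $F^r$ but not in $I$. By Proposition \ref{boundary}, the image of this vector belongs to some $\cc_\alpha$. Hence
\begin{equation}\label{incidence}
F_x\in\Omega_\alpha\quad\text{for some }\alpha .
\end{equation}

The Hodge filtration is algebraic on $B^\times$, and our trivialization is one of the algebraic bundle $\hc$ on the whole of $D$. So, if $D$ was chosen small enough, the Pl\"ucker coordinates of $F_x$ are given by analytic functions on $D$ without common zeros on $D^\times$. Substituting them in the equations of $\Omega_\alpha$, we obtain a closed analytic subspace $\mathcal A_\alpha$ of the affinoid $D_{\C_p}$. It has finitely many irreducible components. By (\ref{incidence}), the finitely many $\mathcal A_\alpha$ cover $\Sigma_D$.

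\medskip
$\bullet$ {\it Algebraic equations for $\Sigma_D$.}

Let $\mathcal A$ be a reduced irreducible component of some $\mathcal A_\alpha$ which meets $D^\times$. Choose a $\C_p$-point $a\in\mathcal A\cap D^\times$. On the formal neighbourhood of $a$, the parallel transport of the Hodge filtration to $V_a=\overline W$ is
$$
\widehat\Phi(x)=\exp\Big(\sum_iN_i\log\frac{u_i(x)}{u_i(a)}\Big)F_x .
$$
Since $\Omega_\alpha$ is invariant under the algebraic group of the $\exp(z\cdot N)$, the formal scheme $\widehat\Phi^{-1}(\Omega_\alpha)$ is the completion of $\mathcal A_\alpha$ at $a$.

The formal map $\widehat\Phi$ depends only on the algebraic connection and on the algebraic filtration. Under the isomorphism $\C_p\cong\C$ it is therefore the Taylor expansion of the complex period map at $a$. The variety $B$ is geometrically irreducible, because it is smooth and connected and has a $K$-point. So Lemma \ref{AS} applies to $B^\times$ and $\cc_\alpha$. It gives a nonzero regular function $h$ on $B^\times_{\C_p}$ which vanishes on the completion of $\mathcal A$ at $a$.

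Multiplying by a power of $u_1\cdots u_n$, we may assume that $h$ is regular on $B_{\C_p}$. The Noetherian domain $\oc(\mathcal A)$ injects into its completion at $a$, so $h$ vanishes on all of $\mathcal A$. The product of these finitely many functions is nonzero and vanishes on $\Sigma_D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Choose the isomorphism $\C_p\cong\C$ compatibly with $v$ and with the given embedding of $K$ in $\C$. The special fibre of the model has no closed point of degree $\leq4$, so every smooth hypersurface of $Y_{K_v}$ is mild. By Theorem \ref{local}, the exceptional $K$-rational hypersurfaces are not Zariski dense over $K_v$. The Zariski closure of a set of $K$-points commutes with extension of the base field, so they are not Zariski dense over $K$ either. We take for $U$ the set of smooth members outside their closure.
\end{proof}

\end{document}
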